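# Conway mutation and the full knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zibrowius proved that Conway mutation preserves the $\delta$-graded vector space $\widehat{HFK}$. We prove the corresponding statement for the full knot Floer complex over $\mathbb F[U,V]$. More precisely, the bigraded complexes of two mutant knots differ only in the Alexander gradings of their four-generator square summands. Hence mutants have the same torsion order, their Dehn surgeries have isomorphic ungraded Heegaard Floer homology, and their satellites have knot Floer homology of the same rank. The proof uses modules with curvature determined by a matching, as in bordered knot Floer homology.

## 1. Introduction

The purpose of this paper is to determine which part of the knot Floer complex of [OS3] and [Ras] can change under Conway mutation.

Let $\mathbb F=\mathbb Z/2$ and $\mathcal R=\mathbb F[U,V]$. The complex $CFK(K)$ of a knot $K\subset S^3$ is finitely generated and free over $\mathcal R$. It has a bigrading $(\mathrm{gr}_w,\mathrm{gr}_z)$, in which $U$, $V$ and the differential have degrees $(-2,0)$, $(0,-2)$ and $(-1,-1)$. The Alexander grading is $A=\frac12(\mathrm{gr}_w-\mathrm{gr}_z)$, and $\delta=\frac12(\mathrm{gr}_w+\mathrm{gr}_z)$. A *square* is the complex
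$$\partial x_0=Ux_1+Vx_2,\qquad \partial x_1=Vx_3,\qquad \partial x_2=Ux_3,$$
in any bigrading. Its generators lie in a single $\delta$-grading.

Suppose a sphere meets $K$ transversely in four points. Cut along it, and reglue by an orientation-preserving involution that permutes the four points freely. Knots related by a sequence of such moves are *Conway mutants*. We prove the following.

**Theorem 1.1.** *Let $K$ and $K'$ be Conway mutant knots. There are bigraded homotopy equivalences over $\mathcal R$*
$$CFK(K)\simeq C\oplus Q,\qquad CFK(K')\simeq C\oplus Q',$$
*where $Q$ and $Q'$ are direct sums of squares, with the same number of squares in each $\delta$-grading. In particular, the $\delta$-graded homotopy type of $CFK(K)$ is invariant under mutation.*

(The squares can move: the Kinoshita–Terasaka and Conway knots have different bigraded knot Floer homology [OS4].)

**Corollary 1.2.** *Let $K$ and $K'$ be Conway mutant knots.*

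1. *$HFK^-(K)\cong HFK^-(K')$ as $\delta$-graded $\mathbb F[U]$-modules. In particular, the torsion orders [JMZ] agree.*
2. *For every rational $r\ne0$, $HF^+(S^3_r(K))\cong HF^+(S^3_r(K'))$ as ungraded $\mathbb F[U]$-modules.*
3. *The closed manifolds obtained by gluing a given bordered three-manifold to the two knot exteriors have $\widehat{HF}$ of the same rank. For every pattern $P$, the satellites $P(K)$ and $P(K')$ have $\widehat{HFK}$ of the same rank.*

The $U=V=0$ case of $\delta$-graded invariance was conjectured by Baldwin and Levine [BL]. After partial results [LC, Zi1], it was proved by Zibrowius [Zi2] using immersed curves. That theorem counts the generators of a minimal model for $CFK$, but it does not compare the differentials, on which all of Corollary 1.2 depends. Theorem 1.1 implies that the concordance invariants derived from $CFK$ agree, but its main content concerns the torsion summands, which those invariants do not see.

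A Conway mutation is a composite of at most two genus two mutations in the knot exterior [DGST]. Part (3) therefore confirms, for these mutations, the rank conjectures of Baldwin–Sivek [BS] and Moore–Starkston [MS]. For mutation in Khovanov-type theories, see [Jae, KWZ1, KWZ2].

The starting point is the method of Ozsváth and Szabó in [OS8]. They cut a knot along a sphere and give each side a module whose curvature records how the endpoints are matched. A pairing theorem then recovers the knot complex modulo $UV$. We use a six-variable version of this construction for the Conway sphere, which is also a specialization of Zibrowius's $CFT^-$ [Zi1]. The pairing theorems of [OS8] and [Zi1] set $UV=0$ and $U=V=0$ respectively, so we prove the one we need in Section 5.

In this model the curvature is $(ua+u'b)(c+d)$, and mutation exchanges $c$ and $d$. In characteristic two, this exchange belongs to a one-parameter group of symmetries of the curvature. We show that the obstruction to trivializing the resulting deformation is dual to a trace. For an indecomposable module, this gives two possibilities. Either the deformation is invisible in the pairing, or $U$ and $V$ act null-homotopically and the module contributes only squares. The theorem of [Zi2] is used only at the end, to count the squares.

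Several ingredients have precedents. The placement of four basepoints around one intersection point comes from [OS9]. Triangle counts are used to produce morphisms of bordered modules in [Coh]. Our grading condition is the window condition of [Seg]. The deformation is governed by the map $\Phi\Psi$ of [Sar, Ze1], and our trace formula resembles the Lefschetz formula of [Ze3]. The use of traces on indecomposable modules is modelled on [BC] and [CB].

### 1.1. Organization

Section 2 describes Heegaard diagrams for tangles. Section 3 sets up the algebra and states a rigidity theorem. Section 4 defines the curved module of a diagram, and Section 5 proves the pairing theorem. The trace formula is established in Section 6 and used to prove rigidity in Section 7. Section 8 proves Theorem 1.1 and Corollary 1.2.

## 2. Heegaard diagrams

### 2.1. Tangles

Let $B$ be the round ball and $S=\partial B$. Let $w$ be the south pole, $w'$ the north pole, and $\gamma$ the equator. Fix antipodal points $z,z'\in\gamma$. Mark points $a$ and $c$ just south and north of $z$, and points $d$ and $b$ just south and north of $z'$. Let $\gamma_1\subset\gamma$ be the arc from $z$ to $z'$ that has the southern hemisphere on its right.

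A *tangle* is a pair of disjoint arcs in $B$ joining $\{w,w'\}$ to $\{z,z'\}$. It is of the *first type* if it joins $w$ to $z$, and of the *second type* otherwise. If $T$ is of the first type and $O$ of the second, then $K(O,T)=(-B,O)\cup(B,T)$ is a knot. Let $\rho$ be the rotation of $B$ exchanging $w$ with $z$ and $w'$ with $z'$.

**Lemma 2.1.** *Mutant knots are related by a sequence of moves $K(O,T)\mapsto K(O,\rho T)$.*

*Proof.* Since the knot is connected, the two sides of the sphere match the four points differently. Of the three mutating involutions, one exchanges the ends of each arc on the first side, one does so on the second side, and the third is their product. The first is a move of the stated form. So is the second, after exchanging the roles of the two balls. ∎

### 2.2. Tangle diagrams

A *tangle diagram* $\mathcal H=(\Sigma,\boldsymbol\alpha^c,\boldsymbol\beta)$ consists of:

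- a surface $\Sigma$ obtained by attaching $n$ handles to $S$, away from $\gamma$ and the marked points;
- the $n$ belt circles $\boldsymbol\alpha^c$ of these handles;
- $n+1$ disjoint circles $\boldsymbol\beta$ cutting $\Sigma$ into two planar pieces, each containing one pole and one of $z,z'$.

The $\beta$-circles must avoid small disks around $z$ and $z'$ containing $a,c$ and $b,d$. Write $\boldsymbol\alpha=\boldsymbol\alpha^c\cup\{\gamma\}$. The components of $\Sigma\setminus\boldsymbol\alpha$ and of $\Sigma\setminus\boldsymbol\beta$ are called *chambers*.

Attach two-handles along $\boldsymbol\alpha^c$ on one side of $\Sigma$ and along $\boldsymbol\beta$ on the other. Fill the two spheres on the $\beta$-side with balls, each containing an unknotted arc joining its pole to $z$ or $z'$. The result has boundary $S$, and $\mathcal H$ *represents* $T$ if it is $(B,T)$. Every tangle has such a diagram, coming from a Heegaard splitting of its exterior.

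**Definition 2.2.** A diagram is *northern* (resp. *southern*) if all handles are attached in that hemisphere. A northern diagram is *symmetric* if $\boldsymbol\beta$ meets $\gamma_1$ in one point, and the circle $\beta_0$ through this point bounds a disk which is the chamber of $w$ and $z$.

**Lemma 2.3.** *Every tangle has a southern diagram. Every tangle of the first type has a symmetric diagram.*

*Proof.* Isotoping $\gamma\setminus\gamma_1$ in $S$ across the feet of the handles does not change the tangle. In this way any diagram can be made southern or northern.

For the second claim, choose a subarc of $\gamma_1$ containing all its intersections with $\boldsymbol\beta$. Stabilize by adding a tube parallel to this subarc. The belt circle of the tube is a new $\beta$-circle, and the new $\alpha$-circle runs along the underside of the tube and back along the subarc. Reroute $\gamma_1$ over the top of the tube. It now meets only the new $\beta$-circle, once.

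Slide that circle over the other $\beta$-circles until it bounds a neighborhood of an arc from $z$ to $w$. Finally, make the diagram northern. ∎

Let $\mathcal H$ be symmetric. The points $a,c,b,d$ may be placed in the four quadrants at $\gamma_1\cap\beta_0$. The *conjugate diagram* $\overline{\mathcal H}$ has surface $-\Sigma$, equator $\beta_0$, belt circles $\boldsymbol\beta\setminus\{\beta_0\}$, and $\beta$-circles $\boldsymbol\alpha$. Its equatorial points are points $p,p'\in\beta_0$ just south and north of $\gamma_1$.

This is a northern diagram. The basepoints $w,w',a,b$ keep their names, while $c$ and $d$ are exchanged. The short arc of $\beta_0$ from $p$ to $p'$ plays the role of $\gamma_1$.

**Lemma 2.4.** *If $\mathcal H$ represents $T$, then $\overline{\mathcal H}$ represents $\rho T$.*

*Proof.* Consider the Heegaard splitting of $S^3$ given by $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$. The compressing disks cut each handlebody into two balls. Let $\Omega\subset\Sigma$ be a thin quadrilateral along $\gamma_1$ with vertices $p,z,p',z'$. Join $z,z'$ to $w,w'$ by unknotted arcs in the $\beta$-balls. Join $p,p'$ to $w,w'$ by unknotted arcs in the $\alpha$-balls. Removing a neighborhood of $\Omega$ leaves a tangle whose boundary is parametrized by $\partial\Omega$.

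This tangle is $T$, with $\partial\Omega$ corresponding to the great circle through $w,z,w',z'$. To see this, join the two $\alpha$-balls along the equatorial disk, and take the flat disk that the great circle bounds there. Shrink it towards the diameter $zz'$, trailing arcs from the poles. Then push the diameter across the equatorial disk onto $\gamma_1$. The result is $\Omega$ with its two arcs.

The same construction for $\overline{\mathcal H}$ gives the same oriented three-manifold, disk and arcs. Only the labels of the vertices change, by $p\leftrightarrow z$ and $p'\leftrightarrow z'$. This relabelling is $\rho$. ∎

## 3. Algebra

### 3.1. Curved modules

Let $k$ be $\mathbb F$ or its algebraic closure. Consider a positively graded polynomial ring over $k$, with maximal ideal $\mathfrak m$ and possibly further gradings. A *curved module* with curvature $W$, or matrix factorization, is a graded free module $M$ with a homogeneous endomorphism $D$ satisfying $D^2=W$. Maps between modules of equal curvature form a complex, with $\partial f=Df+fD$. Write $\widehat M=M/\mathfrak mM$, and call $M$ *minimal* if $\widehat D=0$.

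We use the following standard facts.

- A curved module that is finite-dimensional in each degree, with degrees bounded below, is the sum of a minimal one and a contractible one. Thus it is contractible exactly when $\widehat M$ is acyclic.
- Finitely generated minimal modules decompose uniquely into indecomposables.
- A degree zero chain endomorphism of such an indecomposable is invertible or nilpotent.

**Lemma 3.1.** *Let $C$ be a finitely generated free bigraded complex over $k[U,V]$ on which $U$ and $V$ are null-homotopic. Then $C$ is homotopy equivalent to a sum of squares.*

*Proof.* The square $\square$ is the Koszul resolution of $k$. So $C\otimes\square$ is quasi-isomorphic to $\widehat C$, and hence homotopy equivalent to a sum of squares. The hypothesis also makes $C\otimes\square$ a sum of four shifted copies of $C$. Apply uniqueness of decompositions. ∎

Let $L$ be the rank two curved module over $k[x,e]$ with $D=x\kappa+e\kappa'$, where $\kappa,\kappa'$ are the off-diagonal matrix units. Then
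$$\partial\kappa=e,\qquad \partial\kappa'=x,\qquad \partial(\kappa\kappa')=x\kappa+e\kappa'. \tag{3.1}$$
The next lemma is Knörrer periodicity [Kn].

**Lemma 3.2.** *The homology of $\mathrm{End}(L)$ is $k$. Every finitely generated bigraded module $N$ over $k[u,c,x,e]$ with curvature $xe$ is homotopy equivalent to $F\otimes_kL$, for a finitely generated minimal complex $F$ over $k[u,c]$.*

*Proof.* Up to a shift, $\mathrm{Hom}_{k[x,e]}(L,N)$ maps onto $N/xN$ with contractible kernel. Taking $N=L$ gives the first claim.

Differentiating $D^2=xe$ in $x$ shows that $e$ is null-homotopic on $N$. So $\mathrm{Hom}(L,N)$ has a finitely generated minimal model $F$ over $k[u,c]$. The evaluation map $F\otimes L\to N$ becomes an equivalence after applying $\mathrm{Hom}(L,-)$. Its cone is therefore acyclic modulo $x$, hence modulo $\mathfrak m$, hence contractible. ∎

### 3.2. The coefficient ring

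Let $\mathcal P=k[u,u',a,b,c,d]$, with four gradings:

| | $u$ | $u'$ | $a$ | $b$ | $c,d$ |
|---|---|---|---|---|---|
| $\mathrm{gr}_w$ | $-2$ | $-2$ | $0$ | $0$ | $0$ |
| $\mathrm{gr}_z$ | $0$ | $0$ | $0$ | $0$ | $-2$ |
| $g$ | $0$ | $0$ | $1$ | $1$ | $-1$ |
| $j$ | $0$ | $-1$ | $0$ | $1$ | $0$ |

The grading $g-\mathrm{gr}_w-\mathrm{gr}_z$ is positive. "Bidegree" refers to $(\mathrm{gr}_w,\mathrm{gr}_z)$. Put
$$e=c+d,\qquad W=(ua+u'b)e,\qquad r_1=u+u',\qquad r_2=ac+bd.$$

A *narrow module* is a finitely generated module $M$ with curvature $W$ and all four gradings, such that $D$ has degree $(-1,-1,0,0)$ and $M$ has a basis in $g$-degrees $0$ and $1$. **From now on, $\mathrm{Hom}$ and $\mathrm{End}$ over $\mathcal P$ and its graded quotients consist of maps of $g$-degree zero.**

Differentiating $D^2=W$ in a homogeneous basis gives
$$\partial(D_u)=ae,\qquad \partial(D_{u'})=be, \tag{3.2}$$
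where subscripts denote partial derivatives.

Let $\sigma_\lambda$ be the automorphism $c\mapsto c+\lambda e$, $d\mapsto d+\lambda e$ fixing the other variables. It fixes $W$, we have $\sigma_\lambda\sigma_\mu=\sigma_{\lambda+\mu}$, and $\sigma_1$ exchanges $c$ and $d$. Write $M_\lambda=(M,\sigma_\lambda D)$. Note that
$$\sigma_\lambda(r_1)=r_1,\qquad \sigma_\lambda(r_2)=r_2+\lambda(a+b)e. \tag{3.3}$$
By (3.2), $r_i$ is therefore null-homotopic on $M$ if and only if it is null-homotopic on $M_\lambda$.

**Theorem 3.3.** *Let $k$ be algebraically closed, let $M$ be an indecomposable minimal narrow module, and let $r\in\{r_1,r_2\}$. If $r$ is not null-homotopic on $M$, then there is an isomorphism $M/rM\cong M_1/rM_1$ preserving $g$ and the bigrading.*

This is proved in Section 7.

## 4. The curved module of a tangle diagram

Take $k=\mathbb F$. Let $M(\mathcal H)$ be the free $\mathcal P$-module on $\mathbb T_\alpha\cap\mathbb T_\beta$. Its map $D$ counts index one holomorphic disks $\phi$ with weight
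$$u^{n_w(\phi)}u'^{\,n_{w'}(\phi)}a^{n_a(\phi)}b^{n_b(\phi)}c^{n_c(\phi)}d^{n_d(\phi)}.$$

Since $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ represents $S^3$, any two generators are joined by a domain, and the periodic domains are spanned by the four chambers. Each chamber has Maslov index two, and contains one of $w,w'$ and one of $c,d$. This gives a relative bigrading.

The differences $n_a-n_c$ and $n_d-n_b$ are the multiplicities of $\partial\phi$ along $\gamma$ at $z$ and $z'$. Number the two arcs of $\gamma\setminus\{z,z'\}$ by $0$ and $1$, and let $g(\mathbf x)$ record the arc occupied by $\mathbf x$. For one numbering, which depends only on the orientation of $S$,
$$g(\mathbf x)-g(\mathbf y)=(n_a+n_b-n_c-n_d)(\phi). \tag{4.1}$$
A domain from $\mathbf x$ to $\mathbf y$ is determined by its six multiplicities, so these gradings make the sum defining $D$ finite.

For a tangle of the first type, each chamber contains both or neither of $b,w'$. We then set $j(\mathbf x)-j(\mathbf y)=(n_b-n_{w'})(\phi)$.

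Each chamber supports an odd number of boundary degenerations [OS6, Theorem 5.5], so $D^2$ is the sum of the weights of the chambers. Hence
$$D^2=\begin{cases}uad+u'bc+uac+u'bd=W&\text{for the first type,}\\ uad+u'bc+ubd+u'ac=W+r_1r_2&\text{for the second type.}\end{cases}\tag{4.2}$$
In particular, $M(\mathcal H)$ is narrow for a tangle of the first type. Continuation maps show that its homotopy type is independent of the almost-complex structure. We will not need invariance under Heegaard moves.

**Proposition 4.1.** *If $\mathcal H$ is symmetric, then $M(\overline{\mathcal H})\simeq M(\mathcal H)_1$.*

*Proof.* For conjugate almost-complex structures, $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ and $(-\Sigma,\boldsymbol\beta,\boldsymbol\alpha)$ have the same generators and moduli spaces [OS2, Theorem 2.4]. The labels $c$ and $d$ are exchanged. In either diagram, a generator occupies the distinguished equatorial arc exactly when it contains the point $\gamma_1\cap\beta_0$. So the $g$-gradings agree. ∎

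## 5. The pairing theorem

Let $\overline{\mathcal P}=\mathcal P/(r_1,r_2)$ and $\overline M=M\otimes\overline{\mathcal P}$. This ring is a free $\mathcal R$-module, with $U=u=u'$ and $V=ac=bd$. The two curvatures in (4.2) agree over it. Let $\mathbb V$ be the vector space with one generator in each of the bidegrees $(0,-1)$ and $(-1,0)$.

**Theorem 5.1.** *Let $\mathcal H_O$ be a southern diagram for a tangle $O$ of the second type, and $\mathcal H_T$ a northern diagram for a tangle $T$ of the first type. Up to an overall shift, there is a bigraded homotopy equivalence over $\mathcal R$*
$$CFK(K(O,T))\otimes\mathbb V\simeq\mathrm{Hom}\big(\overline M(\mathcal H_O),\overline M(\mathcal H_T)\big).$$

We define a map by counting triangles. We then deform it until the counts take place in an annulus.

### 5.1. The glued diagram

Identify $S\setminus\{w,w'\}$ with $\gamma\times\mathbb R$, with north positive. The circles $\boldsymbol\beta_T$ meet the southern hemisphere in disjoint arcs, since a closed component there could not separate the four endpoints into pairs. Each arc, together with an interval $J\subset\gamma$, bounds a bigon missing $w$.

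Isotope so that the rest of $\mathcal H_T$ lies in a small disk $\Delta_T$ around $w'$. Outside $\Delta_T$, each arc of $\boldsymbol\beta_T$ is then the boundary of a strip $J\times[-\epsilon',\infty)$. Arrange similarly that $\boldsymbol\beta_O$, outside a small disk $\Delta_O$ around $w$, consists of boundaries of strips $I\times(-\infty,\epsilon]$. The heights $\epsilon,\epsilon'$ vary with the arc.

Let $\Sigma$ be $S$ with both sets of handles, which we count as part of $\Delta_O$ and $\Delta_T$. Let primes denote small translates, each meeting the original circle twice and cobounding two *thin bigons* with it. Set
$$\boldsymbol\alpha=\{\gamma\}\cup\boldsymbol\alpha^c_O\cup\boldsymbol\alpha^c_T,\qquad \boldsymbol\beta^O=\boldsymbol\beta_O\cup(\boldsymbol\alpha_T^c)',\qquad \boldsymbol\beta^T=\boldsymbol\beta_T\cup(\boldsymbol\alpha^c_O)'.$$

The diagram $(\Sigma,\boldsymbol\beta^O,\boldsymbol\beta^T,\{w,w'\},\{z,z'\})$ represents $K(O,T)$ with two pairs of basepoints. Let $\mathcal C$ be its complex over $\mathcal R$. The quasi-stabilization formula [Ze1, Section 5] gives
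$$\mathcal C\simeq CFK(K(O,T))\otimes\mathbb V. \tag{5.1}$$

Both tangle diagrams close up to $S^3$. Therefore the triply periodic domains are spanned by the six chambers of $\boldsymbol\alpha,\boldsymbol\beta^O,\boldsymbol\beta^T$ and by the differences of thin bigons.

Suppose a combination of chambers has multiplicity zero at all six basepoints. Comparing $a$ with $c$, $a$ with $w$, and $d$ with $w$ shows that the two chambers of each set of circles have equal coefficients. So the combination is the zero domain. Thus:

$(*)$ *A triply periodic domain is determined, up to thin bigons, by its six multiplicities.*

Equation (4.1) also holds for triangles. Together with the bigrading, it bounds the six multiplicities of a non-negative index zero triangle. By $(*)$, triangle counts are finite.

### 5.2. The comparison map

The diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta^O)$ is the connected sum of $\mathcal H_O$, near $w'$, with standard diagrams for $S^1\times S^2$. For long necks, adding the top generator $\Theta^+$ of such summands is a chain map. So is taking the coefficient of the bottom generator $\Theta^-$. These are the one- and three-handle maps of [OS5, Section 4.3] and [Ze2, Section 5]. Composing with continuation maps, we obtain
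$$\iota\colon M(\mathcal H_O)\to CF(\boldsymbol\alpha,\boldsymbol\beta^O),\qquad \mathrm{pr}\colon CF(\boldsymbol\alpha,\boldsymbol\beta^T)\to M(\mathcal H_T).$$
Let $\mathcal F$ count index zero holomorphic triangles with the weights of Section 4. Define a homogeneous chain map
$$\Xi\colon\mathcal C\to\mathrm{Hom}\big(\overline M(\mathcal H_O),\overline M(\mathcal H_T)\big),\qquad \Xi(f)(\mathbf x)=\mathrm{pr}\,\mathcal F(\iota\mathbf x\otimes f).$$

By Section 3.1, it suffices to show that $\Xi$ is a quasi-isomorphism modulo $(U,V)$. So for the rest of this section we set $u=u'=ac=bd=0$.

Place an extra basepoint in every component of the complement of the curves in $\Delta_O\cup\Delta_T$, except for the components inside thin bigons. Record the total multiplicity at these points by a variable $t$. This gives a map $\Xi_t$ of complexes over $\mathbb F[t]$, which is $\Xi$ at $t=1$. The handle maps remain chain maps: for $(\boldsymbol\alpha,\boldsymbol\beta^O)$ the new points of $\Delta_T$ lie in the region of $w'$, and likewise on the other side.

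### 5.3. A model computation

**Lemma 5.2.** *$\Xi_0$ is a quasi-isomorphism.*

*Proof.* At $t=0$, a domain meets $\Delta_O\cup\Delta_T$ only in thin bigons. For a triangle, the corner conditions force this part to be a union of small triangles, one for each handle. These match each point on a belt circle with the nearest point on its translate. The continuation maps count only constant disks.

A generator of $M(\mathcal H_O)$ or $M(\mathcal H_T)$ has one coordinate on $\gamma$ and the others on belt circles. A generator of $\mathcal C$ has one coordinate on $\boldsymbol\beta_O\cap\boldsymbol\beta_T$ and the others on translates of belt circles. Hence $\Xi_0$ is a direct sum of maps
$$CF(\eta,\eta')\to\mathrm{Hom}(M(\eta),M(\eta')).$$
Here $\eta$ and $\eta'$ are single arcs, lying over intervals $I$ and $J$, and all counts are of polygons in the annulus. If $I$ or $J$ misses $\{z,z'\}$, both sides are acyclic. Assume this is not the case.

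Lift $\gamma$ to $\mathbb R$ so that $z,z'$ lift to the integers and northern bigons run from left to right. For non-integers $p<q$, let $m(p,q)$ be the product of the northern variables $c,b$ at the intervening integers. For $p>q$, use the southern variables $a,d$ instead. For fixed $p$, as $q$ runs over the lifts of a generator, these are exactly the non-zero monomials of the required $g$-degree. Moreover $m(p,q)m(q,s)=m(p,s)$, unless the path doubles back over an integer, in which case the product is zero.

Fix a lift $[p_1,p_2]$ of $I$. The differential of $M(\eta)$ is $p_1\mapsto m(p_1,p_2)p_2$. For a lift $[q_1,q_2]$ of $J$, the differential of $M(\eta')$ is $q_2\mapsto m(q_2,q_1)q_1$.

Both sides split over the lifts of $J$. On the right, the summand has basis $f_{il}\colon p_i\mapsto m(p_i,q_l)q_l$. Let $[p\preceq q]$ be $1$ if $\lfloor p\rfloor\le\lfloor q\rfloor$, and $0$ otherwise. Then $\partial f_{11}=0$ and
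$$\partial f_{22}=[p_2\preceq q_2]f_{12}+[q_2\preceq p_2]f_{21},\qquad \partial f_{12}=[q_2\preceq p_1]f_{11},\qquad \partial f_{21}=[p_2\preceq q_1]f_{11}.$$
This complex is acyclic if the two lifts share no integer. Otherwise its homology has basis $f_{11},f_{12}$ when $q_2<p_2$, and basis $f_{11},f_{21}$ when $p_2<q_2$.

On the left, disjoint lifts contribute nothing. Overlapping lifts contribute two generators, one at each end of the overlap, joined by a bigon. This bigon counts exactly when the overlap contains no integer.

It remains to count triangles. A generator at $(q_l,\epsilon)$ is a vertex of the embedded triangle $[p_1,q_l]\times[0,\epsilon]$, which contributes $f_{1l}$. A generator at $(p_i,-\epsilon')$ is a vertex of the embedded triangle $[q_1,p_i]\times[-\epsilon',0]$, which contributes $f_{i1}$. Every other index zero class is obtained by adding one of the bigons over $I$ and $J$ and subtracting the other, so it has a negative multiplicity. The two generators therefore map to the basis found above. ∎

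*Proof of Theorem 5.1.* By $(*)$, we can give the six variables rational weights so that, with $t$ of weight one, every triply periodic domain has weight zero. The cone of $\Xi_t$ is then a $\mathbb Q$-graded complex of free $\mathbb F[t]$-modules.

We claim that its homology is finitely generated over $\mathbb F[t]$. This is clear for the source of $\Xi_t$. The target is finitely generated over $\mathbb F[t,ad,bc]$. Consider $\mathcal H_O$ with its extra basepoints, before any variable is set to zero. The coefficient of $u'$ in its curvature is $bc+t^nac$ for some $n$, because its northern chamber contains no extra basepoint. Differentiating in $u'$ and then specializing shows that $bc$ is null-homotopic. The coefficient of $u$ for $\mathcal H_T$ shows in the same way that $ad$ is null-homotopic. This proves the claim.

By Lemma 5.2, $t$ acts surjectively on this finitely generated graded module, which is therefore zero. So the cone is acyclic at $t=1$. Thus $\Xi$ is a homotopy equivalence, and the theorem follows from (5.1). ∎

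## 6. A trace formula

In this section and the next, $k$ is algebraically closed and $M$ is a minimal narrow module with a fixed homogeneous basis.

### 6.1. An algebra of differential operators

Let $\mathbf M=M\otimes_kk[[\lambda]]$, with $\mathbf D=\sigma_\lambda D$. Define divided derivatives by $\theta_n(\lambda^m)=\binom mn\lambda^{m-n}$. Let $\mathcal D$ be the space of finite sums
$$s=\sum_n\sigma_\lambda(f_n)\,\theta_n,\qquad f_n\in\mathrm{End}(M). \tag{6.1}$$
By the Leibniz rule, $\mathcal D$ is an algebra of $\mathcal P$-linear operators on $\mathbf M$. It contains $\mathbf D$, so it has a differential $[\mathbf D,-]$. Put
$$\Lambda=H_*(\mathcal D),\qquad \mathbf H=H_*(\mathrm{Hom}(M,\mathbf M)).$$
Then $\mathbf H$ is a left $\Lambda$-module. So is the graded dual $\Lambda^*$, by $(s\chi)(s_0)=\chi(s_0s)$.

Define
$$G=\frac{\mathbf D+D}{\lambda e},\qquad \xi=eG.$$
These are cycles in $\mathrm{Hom}(M,\mathbf M)$, up to a shift of $g$ for $G$, because $\mathbf D^2=D^2$. The inclusion $1\colon M\to\mathbf M$ satisfies
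$$\partial(1)=\lambda\xi. \tag{6.2}$$

**Proposition 6.1.** *There are a homogeneous map of left $\Lambda$-modules $\pi\colon\Lambda^*\to\mathbf H$ and a functional $\chi\in\Lambda^*$ such that:*

- *$\pi(\chi)=[\xi]$;*
- *$\chi$ is supported in degree zero for all gradings;*
- *$\chi$ vanishes on the nilpotent elements of degree zero.*

We prove this using local cohomology. Let $\check C$ be the stable Koszul complex on variables $x_1,\dots,x_4$, with components obtained by inverting $x_I=\prod_{i\in I}x_i$. A family $(\varphi_I)$ satisfying
$$\partial\varphi_I=\sum_{i\in I}x_i\varphi_{I\setminus i}$$
defines a cycle $\sum\varphi_I/x_I$ with coefficients in $\check C$, which lifts $\varphi_\emptyset$. Its *residue* is the constant term of $\varphi_{\{1,2,3,4\}}$. Local cohomology and residues are unchanged by $\mathbb F$-linear changes of the variables.

### 6.2. The specialization $a=b=1$

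A superscript $\circ$ denotes this specialization. Then $M^\circ$ has curvature $r_1e$ over $k[u,u',c,d]=k[u,c,r_1,e]$. By (3.2),
$$\nu=G\,(D_u+D_{u'})$$
is a cycle in $\mathrm{Hom}(M^\circ,\mathbf M^\circ)$.

By Lemma 3.2, $M^\circ\simeq F\otimes L$, with $x=r_1$. The homology of $M^\circ/(u,c,d)$ is then $\widehat F$. Since $\sigma_\lambda$ is trivial modulo $(c,d)$, the assignment $s\mapsto f_0$ induces an algebra homomorphism $\Lambda\to\mathrm{End}(\widehat F)$. We write it as $s\mapsto\bar s$.

Let $A$ and $N$ be the diagonal matrices with entries $A$ and $\binom A2$ modulo two on a homogeneous basis of $F$, where $A=\lfloor(\mathrm{gr}_w-\mathrm{gr}_z)/2\rfloor$. For $s$ of degree zero, set
$$\chi(s)=\mathrm{tr}(N\bar s).$$
Such an $\bar s$ preserves $A$, so $\chi(s)$ is its trace on an invariant subspace. Thus $\chi(s)=0$ if $s$ is nilpotent.

**Lemma 6.2.** *The class of $\nu$ lifts to a cycle $\widetilde\nu\in\mathrm{Hom}(M^\circ,\mathbf M^\circ)\otimes\check C$ such that, for every cycle $s\in\mathcal D$ of degree zero,*
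$$\mathrm{Res}\,\mathrm{tr}(s\widetilde\nu)\big|_{\lambda=0}=\chi(s).$$

*Proof.* Let $\psi$ be a homotopy equivalence. Taking a derivative of $D\psi=\psi D$ shows that $\psi$ commutes with $D_u+D_{u'}$ up to homotopy. Taking a divided difference shows that $G\psi\simeq\sigma_\lambda(\psi)G$. So we may assume that $M^\circ=F\otimes L$.

Write $D_F=\sum D_{pq}u^pc^q$, and let $\Phi,\Psi$ be its derivatives in $u$ and $c$. A further derivative of $D_F^2=0$ gives $\Phi\Psi\simeq\Psi\Phi$. We have $\nu=G\Phi$, where $G$ acts only on the factor $F$ and equals $\Psi$ at $e=0$.

By (3.1) and (6.2), $\mathcal I=1+\lambda G\kappa$ is a chain map from $M^\circ\otimes k[[\lambda]]$ to $\mathbf M^\circ$. As a matrix it satisfies $\mathcal I^2=1$. By Lemma 3.2, the class of an endomorphism of $F\otimes L$ is found by setting $r_1=e=0$ and taking a diagonal entry. Applying this to $\mathcal I^{-1}\nu$ gives
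$$\nu\simeq\mathcal I\circ(\Phi\Psi\otimes1).$$

The matrix $D_{pq}$ raises $A$ by $p-q$. Hence $\partial A=u\Phi+c\Psi$, and
$$\partial N=\sum D_{pq}u^pc^q\left((p-q)A+\binom p2-pq+\binom{q+1}2\right)=uX+cY$$
for some $Y$, where
$$X=\Phi A+u\Phi_2,\qquad \Phi_2=\sum\binom p2D_{pq}u^{p-2}c^q.$$
The second divided derivative of $D_F^2=0$ gives $\partial\Phi_2=\Phi^2$. Therefore
$$\partial X=\Phi(u\Phi+c\Psi)+u\Phi^2=c\,\Phi\Psi.$$
From $\partial^2N=0$ we then get $\partial Y=u\,\Phi\Psi$.

Thus $(\Phi\Psi;Y,X;N)$ is a family as above for the variables $(u,c)$. By (3.1), $(1;\kappa',\kappa;\kappa\kappa')$ is one for $(r_1,e)$. Let $\widetilde\nu$ be defined by their tensor product, composed with $\mathcal I$. Its top term is $\mathcal I(N\otimes\kappa\kappa')$, which equals $N\otimes\kappa\kappa'$ because $\kappa^2=0$.

The residue in question is therefore the constant term of $\mathrm{tr}\big(f_0(N\otimes\kappa\kappa')\big)$. The projection $\kappa\kappa'$ selects the generator of the homology of $L/eL$, so this equals $\mathrm{tr}(N\bar s)$. ∎

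### 6.3. Restoring $a$ and $b$

*Proof of Proposition 6.1.* Take $\check C$ over $\mathcal P$, on the variables $u,u',c,d$. Let
$$\check E=\big(\mathcal P[a^{-1}]\oplus\mathcal P[b^{-1}]\to\mathcal P[(ab)^{-1}]\big).$$
Let $\mathcal P^-$ be the top local cohomology of $\mathcal P$, spanned by the monomials with all six exponents negative. Consider the natural maps
$$\mathrm{Hom}(M,\mathbf M)\to\mathrm{Hom}(M,\mathbf M\otimes\check E)\leftarrow\mathrm{Hom}(M,\mathbf M\otimes\check E\otimes\check C)\to\mathrm{Hom}(M,\mathbf M\otimes\mathcal P^-).$$
All of them commute with the action of $\mathcal D$.

We claim that the two outer maps are quasi-isomorphisms. Since $M$ is narrow, matrix entries have $g$-degree $-1$, $0$ or $1$.

- The cone of $\mathcal P\to\check E$ has homology spanned by the monomials that are negative in exactly $a,b$. These have $g\le-2$.
- The cone of $\check E\otimes\check C\to\mathcal P^-$ has homology spanned by the monomials that are negative in exactly $u,u',c,d$. These have $g\ge2$.

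So both cones are exact in the relevant degrees. Since $\check E$ and $\check C$ are bounded, the claim follows.

Pair $\varphi\in\mathrm{Hom}(M,\mathbf M\otimes\mathcal P^-)$ with $s\in\mathcal D$ by taking the coefficient of $(uu'abcd)^{-1}$ in $\mathrm{tr}(s\varphi)|_{\lambda=0}$. This identifies the last complex with the graded dual of $\mathcal D$, as a differential left $\mathcal D$-module. Reading the diagram from right to left defines $\pi$.

By (3.2), $\xi=\partial(a^{-1}GD_u)=\partial(b^{-1}GD_{u'})$. So in the second complex, $\xi$ is homologous to
$$G\,(a^{-1}D_u+b^{-1}D_{u'}),$$
which has coefficients in $\mathcal P[(ab)^{-1}]$. For these coefficients, setting $a=b=1$ is an isomorphism on the part with $g=j=0$, and it carries this element to $\nu$. Lemma 6.2 therefore lifts the class to the third complex, and identifies its image in $\Lambda^*$ with $\chi$. ∎

## 7. Rigidity of indecomposable modules

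Assume now that $M$ is indecomposable. Since $M$ is minimal and $\sigma_\lambda$ is trivial modulo $\mathfrak m$, the formula $\varepsilon(s)=\widehat f_0$ defines a graded algebra homomorphism
$$\varepsilon\colon\Lambda\to\mathrm{End}(\widehat M).$$
Let $\mathfrak j$ be the preimage of the Jacobson radical of $\varepsilon(\Lambda)$. It is a graded two-sided ideal, and $\Lambda/\mathfrak j$ is finite-dimensional and semisimple.

**Lemma 7.1.** *Every element of $\mathfrak j$ of bidegree $(0,0)$ is nilpotent. In particular, $\chi(\mathfrak j)=0$.*

*Proof.* Write a representative $s$ as in (6.1). The matrix $\widehat f_0$ is nilpotent. The $\theta_n$ with $n>0$ commute and have square zero. So $\sum\widehat f_n\theta_n$ is nilpotent, and some power of $s$ has coefficients in $\mathfrak m$. The ideal $\mathfrak m$ is preserved by $\sigma_\lambda$, so higher powers of $s$ have coefficients in arbitrarily high powers of $\mathfrak m$. They also have degree zero for a positive grading, so they vanish eventually. ∎

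The operation $s\mapsto\dot s=[\lambda,s]$ is a derivation of $\mathcal D$ commuting with the differential. It replaces $\theta_n$ by $\theta_{n-1}$ in (6.1), so it gives an exact sequence of complexes
$$0\to\mathrm{End}(M)\to\mathcal D\xrightarrow{\ s\mapsto\dot s\ }\mathcal D\to0. \tag{7.1}$$

**Lemma 7.2.** *If $[\xi]\ne0$, then $s\mapsto\dot s$ maps $\mathfrak j$ onto $\mathfrak j$.*

*Proof.* The map $s\mapsto s\circ\lambda^{-1}$ is an isomorphism of complexes
$$\mathcal D\cong\mathrm{Hom}\big(M,\mathbf M[\lambda^{-1}]/\mathbf M\big).$$
It carries the derivation to multiplication by $\lambda$. By (6.2), the connecting map $\Lambda\to\mathbf H$ is $s\mapsto s[\xi]$. Its kernel $\mathfrak d$ is a left ideal, and it is the image of $H_*(\mathrm{Hom}(M,\mathbf M[\lambda^{-1}]))$. Since $\lambda$ is invertible on the latter, the derivation maps $\mathfrak d$ onto $\mathfrak d$. We show that $\mathfrak d=\mathfrak j$.

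If $s\in\mathfrak j$, then $s\chi=0$ by Lemma 7.1. So $s[\xi]=\pi(s\chi)=0$, and $\mathfrak j\subset\mathfrak d$.

For the converse, note that the cycles in $\mathrm{Hom}(M,\mathbf M[\lambda^{-1}])$ are spanned over $k((\lambda))$ by homogeneous polynomial families of chain maps $f(\lambda)\colon M\to M_\lambda$. Hence $\varepsilon(\mathfrak d)$ is spanned by the coefficients of the polynomials $\widehat f(\lambda)$. Equivalently, it is spanned by their values $\widehat f(\mu)$, for $\mu\in k$.

We claim that these values are nilpotent. This is clear if $f$ has non-zero degree. If $f$ has degree zero, then $\sigma_\mu(f(\mu))\circ f(\mu)$ is a chain endomorphism of $M$, because $\sigma_\mu^2=1$. Its reduction is $\widehat f(\mu)^2$. If it is not nilpotent, it is invertible, and so is $f(\mu)$. Then
$$\sigma_\lambda(f(\mu))^{-1}\circ f(\mu+\lambda)\colon M\to M_\lambda$$
is a chain map of the form $1+\lambda h$. By (6.2), $\xi=\partial h$, contrary to the hypothesis.

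A finite-dimensional algebra spanned by nilpotent elements is nilpotent, by Wedderburn's theorem. So $\varepsilon(\mathfrak d)$ is a nilpotent left ideal of $\varepsilon(\Lambda)$, and $\mathfrak d\subset\mathfrak j$. ∎

**Lemma 7.3.** *If $[\xi]\ne0$, then $\Lambda/\mathfrak j$ is simple. Moreover, $H_*(\mathrm{End}\,M)\to\Lambda$ is injective outside bidegree $(-1,-1)$.*

*Proof.* Write $\Lambda/\mathfrak j=\prod_i\mathrm{End}(E_i)$, where the $E_i$ are graded vector spaces. By Lemma 7.2, the derivation descends to this quotient. Every derivation of this algebra is inner, so ours is the commutator with an element of degree zero. It therefore kills the projection onto any homogeneous component of any $E_i$.

Lift such a projection to $s\in\Lambda$ of degree zero. Then $\dot s\in\mathfrak j$, so by Lemma 7.2 we can change the lift to arrange that $\dot s=0$. By (7.1), $s$ comes from a degree zero chain endomorphism of $M$. So $s$ is invertible or nilpotent, and the projection is $1$ or $0$. It follows that there is only one $E_i$, and that it lies in a single degree.

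Thus $\Lambda/\mathfrak j$ is simple and concentrated in degree zero. By Lemma 7.2, the cokernel of the derivation on $\Lambda$ is a quotient of $\Lambda/\mathfrak j$. The long exact sequence of (7.1) now gives the second claim. ∎

*Proof of Theorem 3.3.* We first show that $[\xi]\in r\mathbf H$. We may assume that $[\xi]\neq0$.

Let $\mathbf r\in\Lambda$ be the class of $\sigma_\lambda(r)$. By (3.2), the class of $(a+b)e$ is zero in $\Lambda$. By (3.3), $\mathbf r$ is therefore central, and it acts on $\mathbf H$ as $r$. Its bidegree is $(-2,0)$ or $(0,-2)$, so $\mathbf r\ne0$ by the hypothesis and Lemma 7.3.

Let $\mathfrak a$ be the annihilator of $\mathbf r$, a bigraded two-sided ideal. Suppose that $\mathfrak a\not\subset\mathfrak j$. Since $\Lambda/\mathfrak j$ is simple, $\mathfrak a$ then contains $1+s$ for some $s\in\mathfrak j$ of bidegree $(0,0)$. This is a unit by Lemma 7.1, contradicting $\mathbf r\neq0$.

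Hence $\mathfrak a\subset\mathfrak j$, and $\chi$ vanishes on $\mathfrak a$. So $\chi=\mathbf r\chi_0$ for some $\chi_0\in\Lambda^*$. Proposition 6.1 gives $[\xi]=r\,\pi(\chi_0)$, as claimed.

Write $\xi=r\xi_0+\partial h$, with $h$ of bidegree $(0,0)$. By (6.2), $1+\lambda h$ is a chain isomorphism from $M/rM$ to $M_\lambda/rM_\lambda$ over $k[[\lambda]]$.

The chain maps of this degree form the kernel of a finite matrix over $k[\lambda]$. Such a map is invertible exactly when its determinant on $\widehat M$ is non-zero. An invertible solution over $k((\lambda))$ thus yields one over $k(\lambda)$. It follows that
$$M/rM\cong M_\mu/rM_\mu\quad\text{for all but finitely many }\mu\in k.$$

The module $M_1$ satisfies the same hypotheses, and $(M_1)_{\mu+1}=M_\mu$. So $M_1/rM_1\cong M_\mu/rM_\mu$ for all but finitely many $\mu$ as well. Choose $\mu$ satisfying both conditions. ∎

## 8. Comparing the knot complexes

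*Proof of Theorem 1.1.* By Lemma 2.1 and uniqueness of decompositions, it suffices to treat $K=K(O,T)$ and $K'=K(O,\rho T)$. Choose a southern diagram $\mathcal H_O$ for $O$ and a symmetric diagram $\mathcal H$ for $T$.

Extend scalars to the algebraic closure $k$, and write $M(\mathcal H)\simeq\bigoplus_iM^i$ with each $M^i$ minimal and indecomposable. Set
$$C^i=\mathrm{Hom}\big(\overline M(\mathcal H_O),\overline{M^i}\big),\qquad C^i_1=\mathrm{Hom}\big(\overline M(\mathcal H_O),\overline{M^i_1}\big).$$
Lemma 2.4, Proposition 4.1 and Theorem 5.1 give, up to overall shifts,
$$CFK(K)\otimes\mathbb V\simeq\bigoplus_iC^i,\qquad CFK(K')\otimes\mathbb V\simeq\bigoplus_iC^i_1.$$
In particular, each summand has a finitely generated minimal model. For each $i$ there are two cases.

- One of $r_1,r_2$ is not null-homotopic on $M^i$. Then $\overline{M^i}\cong\overline{M^i_1}$ by Theorem 3.3, so $C^i\cong C^i_1$.
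- Both are null-homotopic on $M^i$, and hence on $M^i_1$. Taking the components with $j=0$ shows that $u$ and $ac$ are null-homotopic on both modules. By Lemma 3.1, $C^i$ and $C^i_1$ are homotopy equivalent to sums of squares.

So the two complexes tensored with $\mathbb V$ agree up to squares and an overall shift. The free abelian group on indecomposable complexes other than squares is a free module over the Laurent polynomial ring of bigrading shifts. That ring is a domain, so we may cancel $\mathbb V$.

Hence $CFK(K)$ and a shift of $CFK(K')$ become homotopy equivalent over $k$ after adding squares to each. The equivalence is defined over a finite field. Restricting scalars and using uniqueness of decompositions shows that such an equivalence also exists over $\mathbb F$.

The shift is zero. Indeed, setting $V=1$ makes the squares contractible, and leaves homology $\mathbb F[U]$ generated in $\mathrm{gr}_w=0$ for both knots. The same argument with $U=1$ applies to $\mathrm{gr}_z$. We have now shown that $CFK(K)\simeq C\oplus Q$ and $CFK(K')\simeq C\oplus Q'$.

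It remains to count the squares. By the main theorem of [Zi2], the $\delta$-graded Poincaré polynomials of $\widehat{HFK}(K)$ and $\widehat{HFK}(K')$ agree up to a shift. Each square contributes four generators in one $\delta$-grading, so the two polynomials are congruent modulo two. They are non-zero modulo two, because the total rank is odd. Hence they are equal, and $Q$ and $Q'$ have the same number of squares in each $\delta$-grading. ∎

*Proof of Corollary 1.2.* For (1), set $V=0$.

For (2), write $r=p/q$ in lowest terms with $q>0$. By [OS7], $HF^+(S^3_r(K))$ is the homology of a mapping cone. Its source contains $q$ copies of each large surgery complex $A^+_s$. Its target consists of copies of $B^+\simeq CF^+(S^3)$, a complex whose graded self-equivalences are all homotopic.

A square contributes a contractible summand to $B^+$. It contributes homology $\mathbb F$ to exactly one $A^+_s$, and nothing to the others. So the homology of the cone is that of the cone for $C$, plus $q$ copies of $\mathbb F$ for each square.

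For (3), use [LOT, Theorems 11.26 and A.11]. These describe the type $D$ structure of the framed knot exterior in terms of horizontally and vertically simplified bases of $CFK$. Each arrow contributes a chain depending only on its length, and there is one further chain determined by $\tau$ and the framing.

Choose bases respecting the splitting $C\oplus Q$. Each square then contributes the same ungraded summand, whatever its bigrading. So the two exteriors have homotopy equivalent ungraded type $D$ structures. The pairing theorems [LOT, Theorems 1.3 and 11.19] give both claims. ∎

## References

- [BC] D. Benson and J. Carlson, *Nilpotent elements in the Green ring*, J. Algebra 104 (1986).
- [BL] J. Baldwin and A. Levine, *A combinatorial spanning tree model for knot Floer homology*, Adv. Math. 231 (2012).
- [BS] J. Baldwin and S. Sivek, *Framed instanton homology and concordance*, arXiv:2004.08699.
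- [CB] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compositio Math. 126 (2001).
- [Coh] J. Cohen, *Composition maps in Heegaard Floer homology*, preprint (2023).
- [DGST] N. Dunfield, S. Garoufalidis, A. Shumakovitch and M. Thistlethwaite, *Behavior of knot invariants under genus 2 mutation*, New York J. Math. 16 (2010).
- [Jae] T. Jaeger, *Khovanov–Rozansky homology and Conway mutation*, arXiv:1101.3302.
- [JMZ] A. Juhász, M. Miller and I. Zemke, *Knot cobordisms, bridge index, and torsion in Floer homology*, J. Topol. 13 (2020).
- [Kn] H. Knörrer, *Cohen–Macaulay modules on hypersurface singularities I*, Invent. Math. 88 (1987).
- [KWZ1] A. Kotelskiy, L. Watson and C. Zibrowius, *Immersed curves in Khovanov homology*, arXiv:1910.14584.
- [KWZ2] A. Kotelskiy, L. Watson and C. Zibrowius, *On mutation invariance in Khovanov homology*, arXiv:2602.23442.
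- [LC] P. Lambert-Cole, *Twisting, mutation and knot Floer homology*, Quantum Topol. 9 (2018).
- [LOT] R. Lipshitz, P. Ozsváth and D. Thurston, *Bordered Heegaard Floer homology*, Mem. Amer. Math. Soc. 254 (2018).
- [MS] A. Moore and L. Starkston, *Genus two mutant knots with the same dimension in knot Floer and Khovanov homologies*, arXiv:1204.2524.
- [OS2] P. Ozsváth and Z. Szabó, *Holomorphic disks and three-manifold invariants: properties and applications*, Ann. of Math. 159 (2004).
- [OS3] P. Ozsváth and Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).
- [OS4] P. Ozsváth and Z. Szabó, *Knot Floer homology, genus bounds, and mutation*, Topology Appl. 141 (2004).
- [OS5] P. Ozsváth and Z. Szabó, *Holomorphic triangles and invariants for smooth four-manifolds*, Adv. Math. 202 (2006).
- [OS6] P. Ozsváth and Z. Szabó, *Holomorphic disks, link invariants and the multi-variable Alexander polynomial*, Algebr. Geom. Topol. 8 (2008).
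- [OS7] P. Ozsváth and Z. Szabó, *Knot Floer homology and rational surgeries*, Algebr. Geom. Topol. 11 (2011).
- [OS8] P. Ozsváth and Z. Szabó, *Algebras with matchings and knot Floer homology*, arXiv preprint (2019).
- [OS9] P. Ozsváth and Z. Szabó, *On the skein exact sequence for knot Floer homology*, arXiv preprint (2007).
- [Ras] J. Rasmussen, *Floer homology and knot complements*, Ph.D. thesis, Harvard University (2003).
- [Sar] S. Sarkar, *Moving basepoints and the induced automorphisms of link Floer homology*, Algebr. Geom. Topol. 15 (2015).
- [Seg] E. Segal, *Equivalences between GIT quotients of Landau–Ginzburg B-models*, Comm. Math. Phys. 304 (2011).
- [Ze1] I. Zemke, *Quasi-stabilization and basepoint moving maps in link Floer homology*, arXiv:1604.04316.
- [Ze2] I. Zemke, *Link cobordisms and functoriality in link Floer homology*, J. Topol. 12 (2019).
- [Ze3] I. Zemke, *Duality and mapping tori in Heegaard Floer homology*, arXiv:1801.09270.
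- [Zi1] C. Zibrowius, *Peculiar modules for 4-ended tangles*, arXiv:1712.05050.
- [Zi2] C. Zibrowius, *On symmetries of peculiar modules, or $\delta$-graded link Floer homology is mutation invariant*, arXiv:1909.04267.
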